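\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ev}{ev}

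\begin{document}

\title[Dense orbits and simple length rigidity]{On dense mapping class group orbits and simple length rigidity in genus at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition for a representation of a closed surface group in $\SU(n)$ to have a dense mapping class group orbit, for every $n$ and every genus $g\geq 3$. This answers a problem of Goldman for these groups and surfaces. The same method determines the Zariski closure of the orbit of every irreducible Borel Anosov representation in $\SL_n(\C)$. As an application, we prove simple length rigidity of Hitchin representations for every rational linear length function, including the simple root lengths.
\vskip 10pt
\noindent Keywords: character variety; mapping class group; orbit closure; Hitchin representation; simple length rigidity.\\
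\noindent AMS Mathematics Subject Classification (2020): 57K20, 14M35, 22E40.
\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq3$ with fundamental group $\pi$. The group $\Aut^+(\pi)$ of orientation preserving automorphisms acts on representations of $\pi$, and the mapping class group $\Mod(S)$ acts on their conjugacy classes. By a \emph{curve} we always mean an oriented nonseparating simple closed curve, or an element of $\pi$ represented by one. A matrix is \emph{regular} if its eigenvalues are distinct, and \emph{stably regular} if all of its positive powers are regular.

\subsection{Dense orbits of unitary representations}
The action of $\Mod(S)$ on $\Hom(\pi,\SU(n))/\SU(n)$ is ergodic (Goldman \cite{Go3} for $n=2$, Pickrell--Xia \cite{PiX} in general), so almost every orbit is dense. Goldman \cite[\S2]{Go4} asked for necessary and sufficient conditions under which the orbit of a given representation is dense. For $n=2$, Previte and Xia \cite{PrX} proved that a dense image is enough. In higher rank, simple closed curves can behave very differently from the rest of the group: Koberda and Santharoubane \cite{KS} found representations with infinite image in which every simple closed curve has finite order.

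The results in higher rank that we know of concern generic orbits, or assume that the source group is large compared with the target. For instance, Landesman and Litt \cite{LL} classify the finite orbits when $n<\sqrt{g+1}$, and Cantat, Dupont and Martin-Baillon \cite{CDM} treat the analogous dynamical problem for free groups of large rank. In \S\ref{sec:orbits} we prove a criterion with no relation between $g$ and $n$.

\begin{theorema}
For $g\geq3$ and $n\geq2$ there is a finite set of curves $\cC=\cC(g,n)$ such that the following are equivalent for every $\rho:\pi\to\SU(n)$.
\begin{enumerate}[(a)]
\item The $\Mod(S)$-orbit of $[\rho]$ is dense in $\Hom(\pi,\SU(n))/\SU(n)$.
\item The image of $\rho$ is dense, and every finite set of curves has a $\Mod(S)$-translate on which $\rho$ is stably regular.
\item The image of $\rho$ is dense, and $\rho$ is stably regular on some $\Mod(S)$-translate of $\cC$.
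\end{enumerate}
\end{theorema}

A linear group is \emph{neat} if the eigenvalues of each of its elements generate a torsion-free group. For neat images, one curve suffices.

\begin{theoremb}
Let $g\geq 3$ and let $\rho:\pi\to\SU(n)$ have neat image. The orbit of $[\rho]$ is dense if and only if the image of $\rho$ is dense and $\rho(c)$ has $n$ distinct eigenvalues for at least one curve $c$.
\end{theoremb}

\subsection{Zariski closures of orbits}
Katzarkov, Pantev and Simpson \cite{KPS} studied the existence of Zariski dense orbits in higher rank, and Golsefidy and Tamam \cite{GT} studied orbit closures for $\SL_2$. To compare several representations at once, we work with
$$G=\SL_{n_1}(\C)\times\cdots\times\SL_{n_m}(\C),\qquad 2\leq n_i\leq n .$$
For $G$, the words \emph{irreducible}, \emph{regular} and \emph{stably regular} mean that the property holds in every factor.

\begin{theoremc}
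Let $g\geq3$. Let $\rho:\pi\to G$ be irreducible and stably regular on some translate of $\cC(g,n)$, and let $H$ be the Zariski closure of $\rho(\pi)$.
\begin{enumerate}[(a)]
\item The Zariski closure of the $\Aut^+(\pi)$-orbit of $\rho$ is a union of irreducible components of $\Hom(\pi,H)$.
\item The image $\overline H$ of $H$ in $\prod\PGL_{n_i}(\C)$ is connected, and the images of the curves are Zariski dense in $\overline H$.
\end{enumerate}
\end{theoremc}

The hypothesis holds for every irreducible Borel Anosov representation, and in particular for the lifts of every Hitchin representation \cite{La}. Theorem C is false in genus two (Remark \ref{rem:two}).

\subsection{Simple length rigidity}
For $A\in\SL_n(\C)$, let $\lambda(A)=(\lambda_1\geq\dots\geq\lambda_n)$ list the logarithms of the moduli of the eigenvalues. A linear form $\phi$ defines a length function $\ell^\phi_\rho(\gamma)=\phi(\lambda(\rho(\gamma)))$. For $g\geq3$, Bridgeman, Canary and Labourie \cite{BCL} proved that a Hitchin representation is determined by the lengths of the curves when $\phi=\lambda_1$. Wang \cite{Wa} recently proved their conjecture that the same holds, up to duality, when $\phi=\lambda_1-\lambda_n$. Both proofs use transversality properties of Hitchin representations. Theorem C handles all rational forms, such as the simple roots $\lambda_i-\lambda_{i+1}$, and is not restricted to the Hitchin component.

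\begin{theoremd}
Let $g\geq3$. Let $\rho:\pi\to\SL_n(\C)$ and $\rho':\pi\to\SL_{n'}(\C)$ be irreducible Borel Anosov representations, and let $\phi,\phi'$ be linear forms with rational coefficients. Suppose that $\ell^\phi_\rho(c)=\ell^{\phi'}_{\rho'}(c)$ for every curve $c$.
\begin{enumerate}[(a)]
\item Then $\ell^\phi_\rho(\gamma)=\ell^{\phi'}_{\rho'}(\gamma)$ for every $\gamma\in\pi$.
\item If moreover $\rho,\rho'$ are lifts of Hitchin representations, $n=n'$, and $\ell^\phi_\rho$ is not identically zero, then, as representations in $\PGL_n(\R)$, $\rho'$ is conjugate to $\rho$ or to its dual.
\end{enumerate}
\end{theoremd}

\subsection{The method}
Our starting point is the device by which Pan \cite[\S3]{Pa} recovers a hyperbolic cone surface from finitely many simple lengths. Along a sequence of Dehn twists, a trace is an exponential sum in the number of twists, and hidden geometric quantities can be extracted from such identities by a Vandermonde determinant. Bridgeman, Canary and Labourie use twist sequences in a similar way in higher rank, and Lemma \ref{lem:span}(a) below is essentially their infinitesimal argument (compare \cite[Proposition 10.1]{BCL}). Passing from a Dehn twist to the torus that it generates is also a known idea \cite{PrX, GX, Wa}.

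We add two steps. First, we apply the Vandermonde argument to matrix coefficients, and obtain the needed transversality from the topology of $S$, without positivity. Second, the twist directions inside an orbit closure and the complementary twist directions split the twisted homology of $S$. We show that this splitting comes from a splitting of the coefficients.

Section \ref{sec:twist} sets up twist deformations and states the main technical result, Theorem \ref{thm:main}. Sections \ref{sec:coef} and \ref{sec:split} carry out the two steps above. Theorems A, B and C are proved in Section \ref{sec:orbits}, and Theorem D in Section \ref{sec:rigid}.

\section{Twist deformations}\label{sec:twist}

Let $\fg$ be the Lie algebra of $G$, with the form $\langle X,Y\rangle=\sum\operatorname{tr}X_iY_i$. Let $\fa\subset\fg$ be the space of real diagonal elements. The form is positive definite on $\fa$. A superscript $\C$ denotes complexification. A \emph{geometric basis} is a standard system of simple loops $a_1,b_1,\dots,a_g,b_g$ with $\prod[a_i,b_i]=1$.

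\subsection{Twists and homology}
Let $\rho:\pi\to G$ be irreducible, and let $c$ be a curve with $\rho(c)$ regular. Order the eigenvalues of $\rho(c)$. For $\sigma$ near $\rho$ we can write
$$\sigma(c)=u(\sigma)\exp(L_c(\sigma))\,u(\sigma)^{-1},$$
with $u(\sigma)\in G$ and $L_c(\sigma)\in\fa^\C$ holomorphic in $\sigma$. For $X\in\fa^\C$ put $X_c(\sigma)=u(\sigma)Xu(\sigma)^{-1}$.

Choose a geometric basis with $a_1=c$. The \emph{twist} $\tw_c^X\sigma$ is obtained by replacing $\sigma(b_1)$ with $\sigma(b_1)\exp X_c(\sigma)$ and keeping the other generators. Equivalently, the flat bundle is cut along $c$ and reglued by $\exp X_c(\sigma)$. For $X=kL_c(\sigma)$, $k\in\mathbb Z$, this is the action of the $k$-th power of a Dehn twist.

We regard $\fg$ as a local system on $S$ through $\sigma$. The parallel sections of $\fg$ along $c$ are exactly the $X_c(\sigma)$, and each of them defines a class $c\otimes X\in H_1(S,\fg)$. The form on $\fg$ gives a nondegenerate skew intersection form on $H_1(S,\fg)$.

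\begin{proposition}[\cite{Go1, Go2}]\label{prop:goldman}
Let $\sigma:\pi\to G$ be irreducible.
\begin{enumerate}[(a)]
\item If $\sigma(\pi)$ lies in a compact or complex reductive subgroup $H\subset G$ with Lie algebra $\fh$, then $\Hom(\pi,H)$ is smooth at $\sigma$, with tangent space $Z^1(\pi,\fh)$.
\item Under Poincar\'e duality $H^1(S,\fg)\cong H_1(S,\fg)$, the tangent vector of $t\mapsto\tw_c^{tX}\sigma$ corresponds to $\pm c\otimes X$.
\item The derivative of $\langle Y,L_c\rangle$ along a cocycle is, up to sign, the value of the cocycle on $c\otimes Y$.
\end{enumerate}
\end{proposition}

For a compact subsurface $\Sigma$, let $\Sigma^c$ be the closure of its complement, and let $[\Sigma]$ be the image of $H_1(\Sigma,\fg)$ in $H_1(S,\fg)$. Duality and the exact sequence of the pair $(S,\Sigma)$ give
\begin{equation}\label{eq:dual}
[\Sigma]^\perp=[\Sigma^c],\qquad\text{and}\qquad H_1(\Sigma,\fg)\cong[\Sigma]\ \text{ if } H^0(\Sigma^c,\fg)=0 .
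\end{equation}
If $\Sigma$ is connected and $\sigma$ is irreducible on $\pi_1(\Sigma)$, then $H^0(\Sigma,\fg)=H_0(\Sigma,\fg)=0$.

\begin{lemma}\label{lem:glue}
Let $T\subset\Sigma_k\subset\Sigma$ be connected subsurfaces. Suppose that $\sigma$ is irreducible on $\pi_1(T)$ and that the groups $\pi_1(\Sigma_k)$, based in $T$, generate $\pi_1(\Sigma)$. Then for every direct summand $\mathfrak m$ of the local system $\fg$, the images of the $H_1(\Sigma_k,\mathfrak m)$ span $H_1(\Sigma,\mathfrak m)$.
\end{lemma}

\begin{proof}
Take a cocycle on $\pi_1(\Sigma)$ with values in $\mathfrak m^*$ which is a coboundary on every $\pi_1(\Sigma_k)$. Subtract a coboundary so that it vanishes on $\pi_1(T)$. On $\pi_1(\Sigma_k)$ it is then the coboundary of a vector fixed by $\pi_1(T)$. Such a vector is zero, so the cocycle is zero.
\end{proof}

\subsection{Twist systems}
Let $\rho$ be irreducible and regular on a finite set of curves $\cC$. A \emph{family} is a germ of a real analytic map $f:(\R^k,0)\to(\Hom(\pi,G),\rho)$, for some $k$. Let $I(f)$ be the ideal of germs of holomorphic functions $F$ at $\rho$ with $F\circ f=0$. It is a prime ideal.

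\begin{defi}
A \emph{twist system} consists of a family $f$ and real subspaces $\ft_c\subset\fa$, $c\in\cC$, such that for every $c\in\cC$:
\begin{enumerate}
\item[(T1)] $\ft_c$ contains a regular element;
\item[(T2)] $L_c(f(s))-L_c(\rho)\in\ft_c^\C$ for small $s$;
\item[(T3)] if $F\in I(f)$, then $F(\tw_c^Xf(s))=0$ for small $s$ and small $X\in\ft_c^\C$.
\end{enumerate}
\end{defi}

\begin{theorem}\label{thm:main}
Let $g\geq3$ and fix a geometric basis. There is a finite set of curves $\cC(g,n)$, containing this basis, with the following property. Let $\rho:\pi\to G$ be irreducible and regular on $\cC=\cC(g,n)$, let $H$ be the Zariski closure of $\rho(\pi)$, and let $(f,(\ft_c))$ be a twist system with $f$ taking values in $\Hom(\pi,H)$. Then there are arbitrarily small $s$ such that, at $\sigma=f(s)$:
\begin{enumerate}[(a)]
\item the classes $c\otimes X$, with $c\in\cC$ and $X\in\ft_c^\C$, span $H_1(S,\fh)$;
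\item for each $y$ in the basis, $\{X_y(\sigma):X\in\ft_y^\C\}$ is a Cartan subalgebra of $\fh$;
\item $\sigma$ is irreducible on $\langle a_1,b_1\rangle$.
\end{enumerate}
\end{theorem}

Here $H$ is reductive, because $\rho$ is irreducible. Applying (T3) to the equations of $\Hom(\pi,H)$, we see that
\begin{equation}\label{eq:inh}
X_c(f(s))\in\fh\qquad\text{for } c\in\cC,\ X\in\ft_c^\C \text{ and all small } s .
\end{equation}

\subsection{The choice of $\cC$ and $\sigma$}\label{sec:choice}
The proof of Theorem \ref{thm:main} applies the lemmas of Sections \ref{sec:coef} and \ref{sec:split} to finitely many configurations of curves, arcs and subsurfaces. Each application introduces finitely many auxiliary curves and arcs, and calls only on earlier statements. All these choices are topological: they depend on $g$ and $n$, and not on the representation. We make them once, and define $\cC(g,n)$ to be the set of all curves that occur. The lemmas are asserted for the configurations that occur.

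Write $\hol_e$ for parallel transport along a path $e$ in the flat vector bundle of one factor of $G$. If $e$ runs from a curve $c$ to a curve $z$, its \emph{coefficients} are the entries of the matrix of $\hol_e$ in eigenbases of the holonomies of $c$ and $z$. They are holomorphic near $\rho$, and only finitely many of them occur. We may therefore choose $s$, arbitrarily small, so that
\begin{equation}\label{eq:general}
\text{a coefficient which vanishes at } \sigma=f(s) \text{ belongs to } I(f).
\end{equation}
We take $s$ small enough that $\sigma$ is irreducible and that the finitely many instances of (T3) used below hold at $s$. The dimension of a commutant is upper semicontinuous and $\sigma(\pi)\subset H$, so we may also assume that
\begin{equation}\label{eq:comm}
\text{an endomorphism of } \fg \text{ commuting with } \sigma(\pi) \text{ commutes with } H .
\end{equation}
In the next two sections, all holonomies and local systems are those of $\sigma$.

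\section{Nonvanishing of matrix coefficients}\label{sec:coef}

In this section we work in one factor of $G$. We write $ee'$ for the path $e$ followed by $e'$.

\begin{lemma}[Twisting a coefficient]\label{lem:key}
Let $e$ be a path from a curve $c$ to a curve $z$. Let $x$ be a curve disjoint from $c\cup z$ which crosses $e$ once, dividing it as $e=e'e''$. Let $v$ be an eigenvector of $c$ and $\xi$ an eigencovector of $z$. If $\xi(\hol_ev)=0$, then
$$\xi(\hol_{e''}D\hol_{e'}v)=0$$
for every endomorphism $D$ which is diagonal in an eigenbasis of $\hol_x$.
\end{lemma}

\begin{proof}
Let $X\in\ft_x$ be regular, with entries $\mu_k$ in our factor, and let $E_k$ be the spectral projections of $\hol_x$. Twisting along $x$ does not affect the holonomies of $c$ and $z$. By \eqref{eq:general} and (T3),
$$\sum_k \exp(t\mu_k)\,\xi(\hol_{e''}E_k\hol_{e'}v)=0\qquad\text{for all small } t .$$
The $\mu_k$ are distinct, so the derivatives at $t=0$ form an invertible Vandermonde system. Hence every term vanishes.
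\end{proof}

\begin{lemma}\label{lem:handle}
The representation $\sigma$ is irreducible on a one-holed torus $T\subset S$.
\end{lemma}

\begin{proof}
Choose a geometric basis with $\pi_1(T)=\langle a_1,b_1\rangle$, and let $L$ be a parallel subbundle over $T$. Since $\sigma(a_1)$ is regular, $L$ is spanned by eigenvectors of $a_1$, and its annihilator is spanned by eigencovectors of $a_1$.

Let $y$ be one of $a_j,b_j$ with $j\geq2$. Let $x$ be the band sum of $y$ with a parallel copy of $a_1$, along an arc in $T$ which avoids the curves $a_1$ and $b_1$. Then $x$ is disjoint from $a_1$ and crosses $b_1$ once. Based in $T$, it represents $wy^{\pm1}w'$ with $w,w'\in\pi_1(T)$. Lemma \ref{lem:key}, with $c=z=a_1$, $e=b_1$ and $D=\hol_x$, shows that $x$ preserves $L$. Hence so does $y$. Thus $L$ is invariant under $\pi$, and it is zero or the whole bundle.
\end{proof}

\begin{proposition}[Transversality]\label{prop:full}
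Let $c,z$ be disjoint curves with $S\setminus(c\cup z)$ connected. Let $e$ be a simple arc from $c$ to $z$ whose interior avoids $c\cup z$. Then all coefficients of $e$ are nonzero.
\end{proposition}

\begin{proof}
Fix an eigenline of $c$. For a path $p$ from $c$ to a curve $w$, transport this line along $p$, and let $L(p)$ be the smallest $\hol_w$-invariant subspace containing the result. It is the sum of the eigenlines of $w$ in which the transported line has a nonzero coordinate. Put $k(p)=\dim L(p)$. This number does not change when the endpoints of $p$ slide along $c$ and $w$. We must show that $L(e)$ is the whole fibre.

\vskip 5pt
\textbf{Step 1.} \emph{Let $p_0,p_1$ be disjoint simple arcs from $c$ to a disjoint curve $w$, with interiors avoiding $c\cup w$, which leave $c$ on the same side and reach $w$ on the same side. Suppose that some curve $w'$ disjoint from $c\cup w$ crosses $p_0\cup p_1$ exactly once. Then $k(p_0)=k(p_1)$.}

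Cut $S$ along $c\cup w$, and collapse the two boundary circles met by the arcs to marked points. Then $p_0\cup p_1$ becomes an embedded circle through both marked points. Push it off the first point to the left and off the second point to the right. The resulting simple closed curve $x$ is disjoint from $c\cup w$ and crosses each of $p_0$, $p_1$ and $w'$ once. In particular it is nonseparating. One of the two Dehn twists along $x$ takes $p_0$ to $p_1$, up to sliding the endpoints, and the other takes $p_1$ to $p_0$. Lemma \ref{lem:key} with $D=\hol_x^{\pm1}$ gives both $k(p_1)\leq k(p_0)$ and $k(p_0)\leq k(p_1)$.

\vskip 5pt
\textbf{Step 2.} Let $z'$ be a curve disjoint from $c\cup e\cup z$, with $S\setminus(c\cup z\cup z')$ connected. Continue $e$ across $z$ by an arc $e'$ ending on $z'$, so that $ee'$ is simple and the interior of $e'$ avoids $c\cup z\cup z'$. We claim that
\begin{equation}\label{eq:same}
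\hol_{e'}L(e)=L(ee').
\end{equation}
The inclusion $\subset$ is Lemma \ref{lem:key} with $x=z$.

Cut $S$ along $c\cup z\cup z'$, and name the boundary circles so that $e$ runs from $c^+$ to $z^-$ and $e'$ runs from $z^+$ to $z'^-$. Choose an arc $d$ from $c^+$ to $z'^-$, and continue it across $z'$ by an arc $d'$ from $z'^+$ to $z^-$. The four arcs can be chosen simple and disjoint in the cut surface. Indeed, they join the boundary circles in the pattern of a tree, so cutting along them one at a time never disconnects the surface. Lemma \ref{lem:key} with $x=z'$ gives $k(d)\leq k(dd')$. Together with two applications of Step 1, we get
$$k(e)\leq k(ee')=k(d)\leq k(dd')=k(e).$$
This proves \eqref{eq:same}. In particular $L(e)$ is invariant under the loop $e'z'e'^{-1}$.

\vskip 5pt
\textbf{Step 3.} The surface obtained by cutting $S$ along $c\cup e\cup z$ is connected and has genus $g-2\geq1$. Choose a one-holed torus $T$ in it, and join $T$ by a simple arc to the point of $z^+$ opposite to the end of $e$. Transported along this arc, each of the two standard generators of $\pi_1(T)$ is a loop $e'z'e'^{-1}$ as in Step 2. So the nonzero subspace $L(e)$ is invariant under $\pi_1(T)$. By Lemma \ref{lem:handle} it is the whole fibre.
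\end{proof}

\section{Splitting the twisted homology}\label{sec:split}

\subsection{Cycles carried by curves}
We call a pair of pants, a two-holed torus or a three-holed torus in $S$ \emph{good} if its complement is connected. Proposition \ref{prop:full} applies to a simple arc joining two boundary components of a good pair of pants. In particular, $\sigma$ is irreducible on a good pair of pants.

\begin{lemma}\label{lem:span}
\begin{enumerate}[(a)]
\item If $\Sigma$ is a good three-holed torus, then $H_1(\Sigma,\fg)$ is spanned by the spaces $c\otimes\fa^\C$, for finitely many curves $c\subset\Sigma$.
\item If $N$ is a good two-holed torus, then $H_1(N,\fg)$ is spanned by the image of $H_1(Q,\fg)$, for a good pair of pants $Q\subset N$, together with the spaces $c\otimes\fa^\C$, for finitely many curves $c\subset N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may work in one factor. We show that a cocycle which annihilates the listed classes is a coboundary. We view the cocycle as a deformation over $\C[\epsilon]/(\epsilon^2)$. It annihilates $c\otimes\fa^\C$ exactly when it does not change the eigenvalues of $c$.

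(a) Choose disjoint curves $c_1,c_2,c_3$ which cut $\Sigma$ into a ring of three pairs of pants, and a curve $a$ which crosses each $c_i$ once. The pairs of pants are good, and $\Sigma$ retracts onto $a\cup c_1\cup c_2\cup c_3$. Let $A,B,C$ be the matrices of the three arcs of $a$ in eigenbases of the $c_i$. By Proposition \ref{prop:full}, none of their entries is zero. The curve obtained from $a$ by $p,q,r$ Dehn twists along $c_1,c_2,c_3$ has trace
\begin{equation}\label{eq:trace}
\sum_{i,j,k}A_{ij}B_{jk}C_{ki}\,\kappa_i^p\mu_j^q\nu_k^r ,
\end{equation}
where $\kappa_i,\mu_j,\nu_k$ are the eigenvalues of the suitably oriented $c_1,c_2,c_3$. Our list consists of $c_1,c_2,c_3$ and these curves for $0\leq p,q,r<n$.

Consider a deformation which preserves the eigenvalues of the listed curves. In deformed eigenbases, the entries of $A,B,C$ are multiplied by $1+\epsilon x_{ij}$, $1+\epsilon y_{jk}$ and $1+\epsilon z_{ki}$. Applying the Vandermonde determinant to \eqref{eq:trace} three times, we see that each product $A_{ij}B_{jk}C_{ki}$ is unchanged. Hence
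$$x_{ij}+y_{jk}+z_{ki}=0\qquad\text{for all } i,j,k .$$
Put $\alpha_i=-z_{1i}$ and $\beta_j=y_{j1}$. Then $x_{ij}=\alpha_i-\beta_j$, and $\beta_j-y_{jk}=z_{ki}+\alpha_i$ is a number $\gamma_k$ depending only on $k$. So $y_{jk}=\beta_j-\gamma_k$ and $z_{ki}=\gamma_k-\alpha_i$, and the deformation is undone by rescaling the eigenbases. The cocycle is thus a coboundary in $\mathfrak{gl}_{n_i}$, and hence in $\mathfrak{sl}_{n_i}$.

(b) Choose $c_1,c_2$ cutting $N$ into a ring of two good pairs of pants $Q,Q'$, and a curve $a$ crossing each $c_i$ once. Let $A,B$ be the matrices of $a\cap Q$ and $a\cap Q'$. If a deformation is trivial on $Q$, then it preserves the eigenvalues of $c_1,c_2$, and we can choose the deformed eigenbases so that $A$ is unchanged. If it also preserves the traces $\sum A_{ij}B_{ji}\kappa_i^p\mu_j^q$ of the twists of $a$, for $0\leq p,q<n$, then each $A_{ij}B_{ji}$ is unchanged. Since $A_{ij}\neq0$, the matrix $B$ is unchanged, and the deformation is trivial.
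\end{proof}

Given a geometric basis, let $y\in\{a_j,b_j\}$ and $y'\in\{a_{j'},b_{j'}\}$, with $2\leq j<j'$. We denote by $\Sigma(y,y')$ a regular neighbourhood of $a_1\cup b_1\cup y\cup y'$. It is a good three-holed torus. All these subsurfaces contain a regular neighbourhood $T$ of $a_1\cup b_1$, and their fundamental groups generate $\pi$.

\subsection{The projection $\Pi$}
Let $\ft_c^\perp$ be the orthogonal complement of $\ft_c$ in $\fa$. Define subspaces of $H_1(S,\fg)$ by
$$W=\sum_{c\in\cC}c\otimes\ft_c^\C,\qquad W'=\sum_{c\in\cC}c\otimes(\ft_c^\perp)^\C .$$

\begin{lemma}\label{lem:orth}
$H_1(S,\fg)$ is the orthogonal direct sum of $W$ and $W'$.
\end{lemma}

\begin{proof}
Let $c,d\in\cC$, $X\in\ft_c$ and $Y\in\ft_d^\perp$. By (T2), the function $\langle Y,L_d-L_d(\rho)\rangle$ belongs to $I(f)$. By (T3), it vanishes on $\tw_c^{tX}\sigma$ for small $t$. So $c\otimes X$ is orthogonal to $d\otimes Y$, by Proposition \ref{prop:goldman}. Lemmas \ref{lem:glue} and \ref{lem:span}(a), applied to the subsurfaces $\Sigma(y,y')$, show that $W+W'=H_1(S,\fg)$. The sum is direct because the intersection form is nondegenerate.
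\end{proof}

Let $\Pi$ be the projection onto $W$ along $W'$. It preserves $c\otimes\fa^\C$ for every $c\in\cC$. It is self-adjoint, so if it preserves a subspace, then it preserves the orthogonal complement of that subspace.

\begin{lemma}\label{lem:local}
If $\Sigma$ is a good three-holed torus, a good pair of pants or a good two-holed torus, then $\Pi$ preserves $[\Sigma]$.
\end{lemma}

\begin{proof}
For a three-holed torus this follows from Lemma \ref{lem:span}(a).

Let $Q$ be a good pair of pants. By the classification of surfaces, there is a geometric basis such that $Q^c$ is a regular neighbourhood of the union of all its loops except $b_2$ and $b_3$. By Lemma \ref{lem:glue}, $[Q^c]$ is the sum of the spaces $[\Sigma(a_2,y')]$, where $y'$ runs over $a_3$ and the $a_j,b_j$ with $j\geq4$. So $\Pi$ preserves $[Q^c]$, and hence $[Q]=[Q^c]^\perp$.

For a two-holed torus the claim now follows from Lemma \ref{lem:span}(b).
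\end{proof}

\begin{proposition}\label{prop:flat}
Let $\Sigma$ be a good three-holed torus. Then $H_1(\Sigma,\fg)\cong[\Sigma]$, and on this space $\Pi$ is induced by a parallel endomorphism $P$ of the local system $\fg|_\Sigma$, with $P^2=P$.
\end{proposition}

\begin{proof}
The connected surface $\Sigma^c$ is a good pair of pants or contains a one-holed torus. So $H^0(\Sigma^c,\fg)=0$, and the first assertion follows from \eqref{eq:dual}.

The torus has a triangulation with three vertices and six triangles in which every triangle has three distinct vertices. Removing discs around the vertices, we obtain nine arcs which cut $\Sigma$ into six hexagons. Each arc joins two different boundary components. Co-orient the arcs. For each arc $\tau$, let
$$\ev_\tau:H_1(\Sigma,\fg)\longrightarrow H^0(\tau,\fg)$$
give the total coefficient with which a cycle crosses $\tau$. The nine maps are jointly injective, because $\Sigma$ retracts onto the dual graph.

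Cutting $\Sigma$ along $\tau$ gives a good two-holed torus $N$ and an exact sequence
$$0\to H_1(N,\fg)\to H_1(\Sigma,\fg)\xrightarrow{\ \ev_\tau\ }H^0(\tau,\fg)\to H_0(N,\fg)=0 .$$
By Lemma \ref{lem:local}, $\Pi$ preserves the kernel of $\ev_\tau$. So there is a projection $P_\tau$ of $H^0(\tau,\fg)$ with $\ev_\tau\circ\,\Pi=P_\tau\circ\ev_\tau$.

Let $\tau_1,\tau_2,\tau_3$ be the arcs of one hexagon. Trivialize $\fg$ over the hexagon and co-orient the three arcs outwards; changing a co-orientation does not change $P_\tau$. Then $\ev_{\tau_1}+\ev_{\tau_2}+\ev_{\tau_3}=0$. Composing this identity with $\Pi$ and eliminating $\ev_{\tau_3}$ gives
$$(P_{\tau_1}-P_{\tau_3})\circ\ev_{\tau_1}+(P_{\tau_2}-P_{\tau_3})\circ\ev_{\tau_2}=0 .$$
Cutting $\Sigma$ along $\tau_1\cup\tau_2$ leaves a one-holed torus, on which $H_0$ vanishes by Lemma \ref{lem:handle}. Hence $(\ev_{\tau_1},\ev_{\tau_2})$ maps onto $\fg\oplus\fg$, and $P_{\tau_1}=P_{\tau_2}=P_{\tau_3}$.

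The $P_\tau$ therefore fit together into a parallel endomorphism $P$ over $\Sigma$. It induces $\Pi$, since the maps $\ev_\tau$ are jointly injective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (c) is Lemma \ref{lem:handle}. Apply Proposition \ref{prop:flat} to the subsurfaces $\Sigma(y,y')$ of the fixed basis.

We first show that any two of the resulting projections $P,P'$ agree over $T$. By \eqref{eq:dual}, $H_1(T,\fg)$ injects into $H_1(S,\fg)$, so $P-P'$ induces zero on it. Since $T$ retracts onto a graph, this means that $H_1(T,\mathfrak k)=H_1(T,\fg)$, where $\mathfrak k=\ker(P-P')$. The Zariski closure of $\sigma(\pi_1(T))$ is reductive, so $\mathfrak k$ is a direct summand of $\fg|_T$, and $H_0(T,\mathfrak k)=0$. As $\chi(T)=-1$, we get
$$\dim\mathfrak k=\dim H_1(T,\mathfrak k)=\dim H_1(T,\fg)=\dim\fg .$$
Thus $P=P'$ over $T$. At the base point we obtain one projection $P$ of $\fg$ which commutes with $\sigma(\pi)$. By \eqref{eq:comm}, its image $U$ is $H$-invariant.

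Let $y$ be an element of the basis. It belongs to a free basis of the fundamental group of one of our three-holed tori $\Sigma$, so $X\mapsto y\otimes X\in H_1(\Sigma,\fg)$ is injective. Therefore $P$ acts on the elements $X_y(\sigma)$ by the orthogonal projection $\fa^\C\to\ft_y^\C$. In other words,
\begin{equation}\label{eq:U}
X_y(\sigma)\in U\iff X\in\ft_y^\C .
\end{equation}

The space $\fh\cap U$ is an ideal of the reductive algebra $\fh$. Let $\mathfrak l$ be a complementary ideal. By \eqref{eq:inh} and \eqref{eq:U}, $\mathfrak l$ commutes with $X_y(\sigma)$ for all $X\in\ft_y$. By (T1), $\mathfrak l$ is diagonal in an eigenbasis of $\sigma(y)$, so it is fixed by $\sigma(y)$. This holds for all generators $y$, and $\sigma$ is irreducible. Hence $\mathfrak l=0$, that is, $\fh\subset U$.

It follows that $\Pi$ is the identity on each $H_1(\Sigma(y,y'),\fh)$. These spaces span $H_1(S,\fh)$ by Lemma \ref{lem:glue}, so $H_1(S,\fh)\subset W$. The opposite inclusion is \eqref{eq:inh}. This proves (a).

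Finally, let $X\in\ft_y$ be regular. By \eqref{eq:inh}, \eqref{eq:U} and $\fh\subset U$, the centralizer of $X_y(\sigma)$ in $\fh$ is $\{Y_y(\sigma):Y\in\ft_y^\C\}$. This algebra is diagonalizable and self-centralizing in $\fh$, so it is a Cartan subalgebra. This proves (b). \qed

\section{Orbit closures}\label{sec:orbits}

\subsection{Twist systems in an orbit closure}
Let $\rho:\pi\to G$ be irreducible and stably regular on $\cC$, and let $H$ be the Zariski closure of its image. We treat two cases together.

\vskip 5pt
\textbf{Case 1.} $Z$ is the Zariski closure of $\Aut^+(\pi)\cdot\rho$. We put $K=H$ and $\varepsilon=1$.

\textbf{Case 2.} $G=\SL_n(\C)$, $\rho(\pi)$ is a dense subgroup of $\SU(n)$, and $Z$ is the closure of $\Aut^+(\pi)\cdot\rho$ in the usual topology. We put $K=\SU(n)$ and $\varepsilon=\sqrt{-1}$.
\vskip 5pt

In both cases $Z\subset\Hom(\pi,K)$. The orbit is invariant under conjugation by $\rho(\pi)$, so $Z$ is invariant under conjugation by $K$.

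\begin{proposition}\label{prop:open}
In both cases, $Z$ contains a neighbourhood in $\Hom(\pi,K)$ of a point $\sigma$ given by Theorem \ref{thm:main} for some twist system.
\end{proposition}

\begin{proof}
Let $f$ be a family with values in $Z$; the constant family is one. For $c\in\cC$, let $R_c(f)$ be the group of characters $\chi$ of the diagonal torus such that $\chi(\exp L_c)-1\in I(f)$. Put
$$\ft_c(f)=\{X\in\fa: d\chi(X)=0\text{ for all }\chi\in R_c(f)\}.$$
This space depends only on $I(f)$. If a root vanished on it, then a positive power of that root would lie in $R_c(f)$, which is impossible since $\rho(c)$ is stably regular. So (T1) holds. For $\chi\in R_c(f)$, the continuous function $d\chi(L_c(f(s)))$ takes values in a discrete set and is constant. So (T2) holds.

We claim that
\begin{equation}\label{eq:extend}
f'(s,X)=\tw_c^{\varepsilon X}f(s),\qquad X\in\ft_c(f),
\end{equation}
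is again a family with values in $Z$. By Baire's theorem, for a dense set of small $s$, the characters which are trivial on $\exp L_c(f(s))$ are exactly those in $R_c(f)$. For such $s$, the closure of the cyclic group generated by this element contains $\exp(\varepsilon\ft_c(f))$. Here we take the Zariski closure in Case 1, and use Kronecker's theorem in Case 2. Since $Z$ is closed and invariant under the Dehn twist along $c$, it contains $f'(s,X)$ for these $s$. By continuity it does so for all small $s$.

The prime ideals of a Noetherian local ring satisfy the descending chain condition. So we can choose $f$, among all families with values in $Z$, with $I(f)$ minimal. For $f'$ as in \eqref{eq:extend} we have $I(f')\subset I(f)$, and hence $I(f')=I(f)$. This gives (T3), first for $X\in\varepsilon\ft_c(f)$ and then for $X\in\ft_c(f)^\C$ by holomorphy. Thus $(f,(\ft_c(f)))$ is a twist system. Moreover $\ft_d(f')=\ft_d(f)$ for all $d\in\cC$, so \eqref{eq:extend} can be iterated with the same spaces.

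Write $\cC=\{c_1,\dots,c_r\}$. For small $s$, small $X_i\in\ft_{c_i}(f)$ and $h\in K$, the set $Z$ contains
$$h\,\big(\tw_{c_r}^{\varepsilon X_r}\cdots\tw_{c_1}^{\varepsilon X_1}f(s)\big)\,h^{-1}.$$
In Case 1 this remains true for small $X_i\in\ft_{c_i}(f)^\C$, since $Z$ is Zariski closed. Fix $s$ as in Theorem \ref{thm:main}. By part (a) of that theorem and Proposition \ref{prop:goldman}, the derivatives in the variables $(X_1,\dots,X_r,h)$ at $(0,\dots,0,1)$ span $Z^1(\pi,\fh)$ over $\C$. In Case 2 they lie in the real form $Z^1(\pi,\mathfrak{su}(n))$, so they span it over $\R$. In both cases the map is a submersion to $\Hom(\pi,K)$ at this point, and its image contains a neighbourhood of $\sigma=f(s)$.
\end{proof}

\subsection{The Zariski closure}
\begin{proof}[Proof of Theorem C]
After moving $\rho$ in its orbit, we may assume that it is stably regular on $\cC$.

(a) By Proposition \ref{prop:open}, $Z$ contains the irreducible component $V$ of $\Hom(\pi,H)$ through the smooth point $\sigma$. Then $V$ is a component of $Z$, so the orbit meets $V$ in a Zariski dense subset. The union of the finitely many translates of $V$ is closed and invariant, and it contains the orbit. Hence it equals $Z$.

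(b) Let $y$ be an element of the fixed basis. By \eqref{eq:inh} at $s=0$, the algebra $\{X_y(\rho):X\in\ft_y^\C\}$ lies in $\fh$. By Theorem \ref{thm:main}(b), its dimension is the rank of $\fh$. So it is a Cartan subalgebra, and it is fixed pointwise by $\rho(y)$. Hence $\rho(y)$ acts on the identity component $H^\circ$ by an inner automorphism. An element of $G$ which centralizes $H^\circ$ commutes, by (T1), with the images of all the generators, so it is central in $G$. Therefore $H\subset H^\circ\cdot Z(G)$, where $Z(G)$ is the centre, and $\overline H$ is connected. The same observation shows that $\fh$ has trivial centre, so $\overline H$ is semisimple.

By Theorem \ref{thm:main}(c), $H^2(S,a_2;\fh)\cong H_0(S\setminus a_2,\fh)=0$. So every cocycle on $\langle a_2\rangle$ extends to $\pi$, and evaluation at $a_2$ is a submersion $V\to H$ at $\sigma$. Since the orbit is Zariski dense in $V$, the Zariski closure of $\{\rho(\theta(a_2)):\theta\in\Aut^+(\pi)\}$ contains a component of $H$. Each $\theta(a_2)$ is a curve, and each component of $H$ maps onto $\overline H$.
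\end{proof}

\subsection{The closure of a unitary orbit}
\begin{proof}[Proof of Theorem A]
(c)$\Rightarrow$(a). We may assume that $\rho$ is stably regular on $\cC$. By Proposition \ref{prop:open}, the closure of the orbit of $[\rho]$ has nonempty interior. The action of $\Mod(S)$ is ergodic for the symplectic measure on the irreducible locus \cite{PiX}, and this locus is dense (see \cite{NS, Se}). So the closure is the whole space.

(a)$\Rightarrow$(b). If $\rho(\pi)$ lay in a proper closed subgroup $K'$, then the closure of the orbit would lie in the compact image of $\Hom(\pi,K')$. It would then miss the representations with dense image, and these exist because $\pi$ maps onto a free group of rank two. So $\rho(\pi)$ is dense.

The entries of $\rho(\pi)$ lie in a finitely generated field. A ratio of two eigenvalues of $\rho(\gamma)$ has degree at most $n!$ over this field, and only finitely many roots of unity have this property. So there is $M\geq1$ such that $\rho(\gamma)$ is stably regular whenever $\rho(\gamma)^M$ is regular.

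Let $\mathcal F$ be a finite set of curves. The classes $[\rho']$ such that $\rho'(c)^M$ is regular for all $c\in\mathcal F$ form an open set. It contains a generic diagonal representation, because curves are nonzero in homology. Hence the orbit meets this set, which gives (b).

The implication (b)$\Rightarrow$(c) is clear.
\end{proof}

\begin{proof}[Proof of Theorem B]
Necessity follows from Theorem A. For sufficiency, let $Z$ be the Zariski closure of $\Aut^+(\pi)\cdot\rho$ in $\Hom(\pi,\SL_n(\C))$. We claim that $Z$ is irreducible.

Some point of the orbit lies on only one component of $Z$, and hence so does $\rho$. Call its component $V$. Let $c$ be a curve. By neatness, the Zariski closure of $\langle\rho(c)\rangle$ is connected. So the orbit of $\rho$ under the Dehn twist along $c$ has irreducible Zariski closure, which must lie in $V$. Hence this Dehn twist preserves $V$. The Dehn twists along curves generate $\Aut^+(\pi)$, the mapping class group of $S$ with one marked point \cite{FM}. Therefore $Z=V$.

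All curves are equivalent under $\Aut^+(\pi)$. So for each $c\in\cC$, the representations in $Z$ which are regular on $c$ form a nonempty Zariski open subset. Since $Z$ is irreducible, the orbit meets the intersection of these subsets. A regular element of a neat group is stably regular, so condition (c) of Theorem A holds.
\end{proof}

\begin{remark}
The variety $\Hom(\pi,\SL_n(\C))$ is irreducible \cite{RBC}. Using Theorem C in place of ergodicity, the same proofs give Theorems A and B for representations in $\SL_n(\C)$, with ``Zariski dense'' in place of ``dense''. We do not know whether one stably regular curve suffices when the image is not neat.
\end{remark}

\section{Simple length rigidity}\label{sec:rigid}

We use the following property of a Borel Anosov representation $\rho$ (see \cite{GW}). If $|\gamma|$ is the length of the closed geodesic of $\gamma$ in a fixed hyperbolic metric, then there is $\delta>0$ such that
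\begin{equation}\label{eq:gap}
\delta|\gamma|\leq\lambda_i(\rho(\gamma))-\lambda_{i+1}(\rho(\gamma))\leq\delta^{-1}|\gamma|\qquad\text{for all } i \text{ and } \gamma .
\end{equation}
In particular $\rho(\gamma)$ is stably regular for $\gamma\neq1$.

\begin{proof}[Proof of Theorem D]
(a) Regard $\PGL_n(\C)\times\PGL_{n'}(\C)$ as a real algebraic group. Let $\Gamma$ be the image of $\pi$ in it under $(\rho,\rho')$, and let $J$ be the real Zariski closure of $\Gamma$. The complexification of $J$ is the group $\overline H$ attached to $(\rho,\rho',\bar\rho,\bar\rho')$, where the bars on $\rho,\rho'$ denote complex conjugation. By Theorem C and its proof, $J$ is Zariski connected and semisimple, and the images of the curves are Zariski dense in $J$.

After a conjugation, a Cartan subspace $\fa_J$ of $J$ consists of pairs of real traceless diagonal matrices. Let $\Lambda:J\to\fa_J^+$ be the Jordan projection. The pair $(\lambda(\rho(\gamma)),\lambda(\rho'(\gamma)))$ is obtained from $\Lambda(\gamma)$ by sorting the entries in each factor. By Benoist's theorem \cite{Be}, the smallest closed cone $\mathcal L$ containing $\Lambda(\Gamma)$ is convex. By \eqref{eq:gap}, every nonzero element of $\mathcal L$ is regular. Since $\mathcal L\setminus\{0\}$ is connected, the entries occur in the same order throughout this set. After permuting the coordinates, we therefore have
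$$\Lambda(\gamma)=(\lambda(\rho(\gamma)),\lambda(\rho'(\gamma)))\qquad\text{for all }\gamma\in\pi .$$

Put $\psi(X,X')=\phi(X)-\phi'(X')$. It suffices to show that $\psi$ vanishes on $\fa_J$. Suppose that $\psi(Y)\neq0$ for some $Y\in\fa_J$. Let $B$ be the set of elements of $J$ which are conjugate in $J$ to a diagonal pair $(D,D')$, with entries of strictly decreasing moduli, such that $\psi(\lambda(D),\lambda(D'))=0$. By hypothesis, $B$ contains the images of all curves. It is semialgebraic, because $\psi$ has rational coefficients. It has empty interior, because multiplying $(D,D')$ by $\exp(tY)$, for small $t\neq0$, changes the value of $\psi$. So $\dim B<\dim J$, and $B$ is not Zariski dense. This is a contradiction.

(b) Let $J_1,J_2$ be the Zariski closures of the two projections of $\Gamma$ in $\PGL_n(\R)$. They are Zariski connected by Theorem C. By a theorem of Guichard (see \cite{Sa}), the complexification of each is conjugate to one of the following: the principal $\PGL_2$, $\mathrm{PSp}_n$ for $n$ even, $\mathrm{SO}_n$ for $n$ odd, $G_2$ for $n=7$, or $\PGL_n$. These groups are simple. By Goursat's lemma, $J$ is either the full product or the graph of an isomorphism.

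In the first case $\fa_J=\fa_{J_1}\times\fa_{J_2}$, and $\psi|_{\fa_J}=0$ forces $\ell_\rho^\phi=0$, which is excluded. So we are in the second case. For fixed $n$, isomorphic groups in the list are conjugate, and their only outer automorphism is the duality of $\PGL_n$. Hence $\rho'$ is conjugate to $\rho$ or to its dual by some $h\in\PGL_n(\C)$. Both representations are real, so $\bar h^{-1}h$ centralizes a connected irreducible subgroup and is trivial. Thus $h\in\PGL_n(\R)$.
\end{proof}

\begin{remark}\label{rem:two}
Theorem C fails for $g=2$. The quotient of $S$ by the hyperelliptic involution is a sphere with six cone points of order two. Its convex projective structures form a space of dimension $8$ \cite{CG}, while its hyperbolic structures form a space of dimension $6$. A nonhyperbolic structure gives a Hitchin representation $\rho:\pi\to\SL_3(\R)$ with Zariski dense image. The involution reverses every curve $c$, so $\operatorname{tr}\rho(c)=\operatorname{tr}\rho(c)^{-1}$. This equation holds on the whole orbit of $\rho$, and both (a) and (b) fail.
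\end{remark}

\end{document}
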